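\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\bx}{\boldsymbol{\xi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title{Rate of Escape on Linear Groups of Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
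\maketitle

\begin{abstract}
A random walk on a linear group is a product of independent matrices, drawn from a symmetric distribution on a finite set. Its distance from the identity is measured in the group generated by this set.

We determine the rate of escape of all such walks, for $d \times d$ matrices over a field of characteristic $p \geq d$. If the group is infinite, then the expected distance at time $t$ is either at least $ct/\log t$, or equal up to constants to $t^{1-1/(2\nu)}$, for a positive integer $\nu$ that depends only on the group. Every $\nu$ occurs. So the rates of escape of these groups are exactly $\frac12, \frac34, \frac56, \frac78, \frac9{10}, \ldots$ and $1$.
\end{abstract}

\section{Introduction}

Fix a prime $p \geq 5$ and two indeterminates $\alpha,\beta$. Take the $4 \times 4$ matrices
$$ \diag(\alpha,\beta,\alpha,1), \qquad 1+E_{12}, \qquad 1+E_{23}, \qquad 1+E_{34} $$
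over $\F(\alpha,\beta)$, together with their inverses, and multiply $t$ of them, chosen independently and uniformly. The product can usually be written with far fewer than $t$ factors. We will see that the expected number of factors needed is of order $t^{5/6}$.

For a random walk $X_t$ on a group with word length $|\cdot|$, the \emph{rate of escape} is
$$ \lim_{t \to \infty} \frac{\log \E |X_t|}{\log t} , $$
when the limit exists. Yadin \cite{Yadin} proved that the mixer chain on $\Z$ has rate $3/4$. His motivation was the question of which rates are possible; the values known at the time were $1$ and Erschler's $1-2^{-k}$ \cite{Erschler}. For the class of all groups this question has been answered. Lee and Peres \cite{LP} showed that the rate on an infinite group is at least $1/2$. Amir and Vir\'ag \cite{AV} realized every value in $[3/4,1)$, and Brieussel and Zheng \cite{BZ} every value in $[1/2,1]$.

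The groups in \cite{AV,BZ} are built from infinite sequences of parameters. Much less is known for groups of matrices. The rate is $1/2$ on polycyclic groups and on some metabelian groups \cite{Thompson}, it is $3/4$ on $\Z \wr \Z$, and it is $1$ on free groups and on lamplighter groups over $\Z^2$ \cite{Erschler}. As far as we know, no other value has been found for a linear group. The closest earlier work is that of Erschler and Frisch \cite{EF}; see also \cite{EFR}. They decide which linear groups of positive characteristic have a non-trivial Poisson boundary, that is, have $\E|X_t|$ of order $t$. Their criterion uses the transcendence degrees of certain metabelian ``blocks'' of the group.

Our main result, Theorem \ref{thm:main}, treats every infinite finitely generated subgroup $G$ of $\GL_d(K)$, where $K$ has characteristic $p \geq d$. We define an algebraic invariant $\nu(G) \in \{1,2,\ldots,\infty\}$, and prove that the rate of escape exists and equals
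$$ 1 - \frac{1}{2\nu(G)} . $$
When $\nu(G)$ is finite we find $\E|X_t|$ up to constants. Thus the rate does not depend on the generating set, and it never lies strictly between $1/2$ and $3/4$. Only finitely many rates occur in each dimension. The blocks alone do not determine the rate. In the example above each block is diffusive, and the exponent $5/6$ comes from the algebraic relations between different blocks.

Here is the source of the exponent. In the main case $G$ is virtually an extension of a unipotent group by $\Z^r$. We look at the projection of the walk to $\Z^r$ on the scales $h,h^2,\ldots,h^\nu = \sqrt t$. A piece of diameter $h^m$ takes time $h^{2m}$. We show that, once its smaller pieces have been shortened, it can be corrected with $h^{2m-1}$ more letters. So each scale costs $t/h$ in total. For the lower bound, we show that a walk of entropy $t/h$ produces an almost invariant family of subspaces of a Lie algebra, and that such a family must reach dimension $h^{2\nu-1}$.

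The hypothesis $p \geq d$ lets us pass between unipotent groups and Lie algebras. We do not settle the case $p<d$, or that of characteristic $0$. The latter must behave differently: on $\Z \wr \Z$ the entropy and the distance have different exponents, whereas for our groups of finite index $\nu(G)$ they agree, unless the group is virtually abelian.

We first fix notation, define $\nu(G)$, and prove a deterministic bound on distances. Section \ref{sec:walk} states the theorem and proves the entropy bounds. Section \ref{sec:proof} puts the two together.

\subsection{Notation}

Throughout, $K$ is a field of characteristic $p \geq d \geq 2$, which we may take to be algebraically closed. We write $\Fb$ for the algebraic closure of $\F$ in $K$. The \emph{dimension} $\dim \chi$ of a character $\chi$ with values in $K^*$ is the transcendence degree over $\F$ of the field generated by its values.

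$G$ is an infinite finitely generated subgroup of $\GL_d(K)$, and $\mu$ is a symmetric probability measure on $G$ whose support is finite and generates $G$. The word length with respect to this support is $|g|$, and $X_t$ is the product of $t$ independent elements with law $\mu$. Shannon entropy is denoted by $H$. Constants $c,C>0$ may change from line to line. They depend on $G$, $\mu$ and other fixed data, but never on the time or the scale.

Let $\fv$ be the space of strictly upper triangular matrices. Since $\fv^d=0$ and $p \geq d$, the usual series define inverse bijections $\exp : \fv \to 1+\fv$ and $\log : 1+\fv \to \fv$. We use the Lazard correspondence \cite{Lazard}, \cite[Chapters 9--10]{Khukhro}, in the following form. The Baker--Campbell--Hausdorff formula holds on $\fv$, with coefficients in $\F$. Conversely, $\exp(\xi+\eta)$ and $\exp [\xi,\eta]$ are given by fixed group words in $\exp \xi$ and $\exp \eta$. So $\log$ matches the subgroups of $1+\fv$ with the Lie subalgebras of $\fv$ over $\F$. We write $g.\xi = g \xi g^{-1}$.

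For $\xi_1,\ldots,\xi_n \in \fv$, the matrix $\log \prod_i \exp(z\xi_i)$ is a polynomial in $z$ of degree less than $d$. It has no constant term, and its linear coefficient is $\sum_i \xi_i$. Since $\sum_{z \in \F^*} z^{k-1} = 0$ for $2 \leq k < p$, we get
\begin{equation} \label{eqn:sum}
\sum_{i=1}^n \xi_i = - \sum_{z \in \F^*} z^{-1} \log \prod_{i=1}^n \exp(z \xi_i) .
\end{equation}
The number of terms on the right does not depend on $n$. This will be used for both the upper and the lower bound.

\subsection{The Index of a Linear Group}

Suppose that $G$ is virtually solvable. By the Lie--Kolchin theorem we may assume, after conjugating, that a normal subgroup $G_0$ of finite index is upper triangular. The group $N = G_0 \cap (1+\fv)$ consists of the unipotent elements of $G_0$, so it is normal in $G$. Shrinking $G_0$, we may assume that $G_0/N \cong \Z^r$. Put
$$ \fn = \log N , \qquad \fu = \text{the $K$-span of } \fn . $$

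List the positions above the diagonal in order of non-decreasing distance from the diagonal. Let $\fn_i$ consist of the elements of $\fn$ that vanish in the first $i$ positions, and let $N_i = \exp \fn_i$. The $i$-th entry embeds
$$ M_i = \fn_{i-1}/\fn_i \cong N_{i-1}/N_i $$
in $K$. The group $G_0$ acts on $M_i$ through multiplication by a character $\chi_i$, the ratio of two diagonal entries. The $M_i$ play the role of the blocks of \cite{EF}. We call $G$ \emph{tame} if it is virtually solvable and $\dim \chi_i \leq 1$ whenever $M_i \neq 0$.

\begin{prop} \label{prop:split}
Let $G$ be tame. There is a free abelian group $A \leq G_0$ of simultaneously diagonalizable matrices such that $A \cap N = \{1\}$ and $\Gamma = NA$ has finite index in $G$. Every character of $A$ that occurs in $\fu$ has dimension at most $1$.
\end{prop}

\begin{proof}
Let $\bar A = G_0/N$, with basis $a_1,\ldots,a_r$, and let $\Lambda = \F[\bar A]$. For a power $q$ of $p$, let $\bar A^q$ be the subgroup of $q$-th powers, and let $\mathfrak m_q$ be the ideal generated by the elements $a_l^q-1 = (a_l-1)^q$. By Shapiro's lemma,
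$$ H^2(\bar A^q,M_i) = \mathrm{Ext}^2_\Lambda(\Lambda/\mathfrak m_q , M_i) , $$
and restriction to a smaller $\bar A^{q'}$ is induced by $\Lambda/\mathfrak m_{q'} \to \Lambda/\mathfrak m_q$. The ideals $\mathfrak m_q$ are cofinal with the powers of $\mathfrak m_1$. So the direct limit over $q$ is the local cohomology module $H^2_{\mathfrak m_1}(M_i)$. By Grothendieck's theorem, local cohomology vanishes in degrees above the dimension of the support \cite[Theorem 6.1.2]{BS}. For $M_i$ this dimension is at most $1$. Hence every extension of $\bar A^q$ by $M_i$ splits over some $\bar A^{q'}$.

It follows by induction on $i$ that some $\bar A^q$ lifts to a subgroup of $G_0/N_i$. Indeed, the preimage in $G_0/N_i$ of a lift to $G_0/N_{i-1}$ is such an extension. For the last $i$ we get a lift to $G_0$. Let $A$ be its group of $p$-th powers. The $p$-th power of any element of $\GL_d(K)$ is diagonalizable, since $p \geq d$. As $A$ is abelian, it is simultaneously diagonalizable.

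A character $y$ of $A$ that occurs in $\fu$ occurs in some $K\fn_{i-1}/K\fn_i$, and then $M_i \neq 0$. An element of $\F[A]$ killed by $\chi_i$ annihilates $M_i$, so it is killed by $y$. Thus the ring $\F[y(A)]$ is a quotient of $\F[\chi_i(A)]$, and $\dim y \leq 1$.
\end{proof}

For tame $G$ we now have a decomposition $\fu = \bigoplus_y \fu_y$ into weight spaces of $A$. Let $P_y$ be the projection onto $\fu_y$.

\begin{dfn} \label{dfn:index}
A sequence $y = (y_1,\ldots,y_j)$ of characters of $A$ is a \emph{chain} if there are weight vectors $\eta_1,\ldots,\eta_j \in \fu$ such that
$$ v_1 = \eta_1 , \qquad v_l = [\eta_l , v_{l-1}] \quad (2 \leq l \leq j) $$
are non-zero and $v_l \in \fu_{y_l}$. If $\dim y_l = 1$, choose $a_l \in A$ so that $x_l = y_l(a_l)$ is transcendental. Otherwise put $a_l = 1$ and $x_l = 1$. A set $I \subset \{1,\ldots,j\}$ is \emph{independent} for $y$ if $(x_l)_{l \in I}$ is algebraically independent over $\F$. This does not depend on the choice of the $a_l$.

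Define integers $\nu_l = \nu_l(y)$ as follows. Let $\nu_0=1$. If $\dim y_l = 0$, let $\nu_l = \nu_{l-1}$. If $\dim y_l = 1$, let
\begin{equation} \label{eqn:nu}
\nu_l = 1 + \max \Big\{ \sum_{i \in I} \nu_i \ : \ I \subset \{1,\ldots,l-1\} , \ I \cup \{l\} \text{ is independent} \Big\} .
\end{equation}
The \emph{index} $\nu(G)$ is the largest of the numbers $\nu_l(y)$ over all chains, or $1$ if there are no chains. If $G$ is not tame, set $\nu(G) = \infty$.
\end{dfn}

Chains have length less than $d$, so there are finitely many of them. An initial segment of a chain is a chain. We have made some choices along the way, and Theorem \ref{thm:main} will show that $\nu(G)$ does not depend on them.

For a chain $y$, let $\omega_l$ be the maximum of $\sum_{i \in I} \nu_i$ over all independent $I \subset \{1,\ldots,l\}$.

\begin{lem} \label{lem:nu}
We have $\nu_1=1$ and $\nu_{l-1} \leq \nu_l \leq 2\nu_{l-1}$. Also $\omega_l \leq 2\nu_l-1$, with equality if one of $x_1,\ldots,x_l$ is transcendental.
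\end{lem}

\begin{proof}
This is clear up to and including the first transcendental term, and nothing changes at a term with $x_l=1$. Suppose that $x_l$ and an earlier term are transcendental. Let $I \subset \{1,\ldots,l-1\}$ be an independent set attaining $\omega_{l-1}$. By the exchange property, $I \cup \{l\}$ becomes independent after removing at most one element of $I$. So by induction
$$ \nu_{l-1} - 1 = \omega_{l-1} - \nu_{l-1} \leq \nu_l - 1 \leq \omega_{l-1} = 2\nu_{l-1}-1 . $$
By \eqref{eqn:nu}, the largest sum over independent subsets of $\{1,\ldots,l\}$ containing $l$ is $2\nu_l-1$. This is at least $\omega_{l-1}$, so it equals $\omega_l$.
\end{proof}

In particular, $\nu(G) \leq 2^{d-2}$ for tame $G$.

\begin{exa} \label{exa:all}
Let $G$ be generated by $a = \diag(x_{d-1},\ldots,x_1,1)$ and the matrices $1+E_{i,i+1}$, where each $x_l$ is transcendental. Then $G$ is tame, we may take $A = \langle a \rangle$, and $\fu = \fv$. The vectors $v_l = E_{d-l,d}$ give a chain with $y_l(a) = x_l$.

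Let the $x_l$ alternate between two indeterminates $\alpha$ and $\beta$. This chain then has $\nu_l = l$. In any chain an independent set has at most two elements, so $\nu_l \leq \nu_{l-1}+1$. Hence $\nu(G) = d-1$. The case $d=4$ is the example of the introduction.

If instead the $x_l$ are algebraically independent, then $\nu(G) = 2^{d-2}$. So Erschler's rates $1-2^{-k}$ occur on linear groups, and give the largest rate below $1$ in each dimension.
\end{exa}

\subsection{Distance Bounds}

In this section $G$ is tame and $\nu = \nu(G)$. We bound the distance between the ends of a path in $\Gamma = NA$ in terms of its image under the projection $\pi : \Gamma \to A$. Identify $A$ with $\Z^r$, and write $|a|_1$ for the $\ell^1$ norm.

Fix a finite set $S \subset \Gamma$, and a finite set $\Xi \subset \fn$ with $S \subset \exp(\Xi) A$. A \emph{path} is a sequence $\gamma = (\gamma_0,\ldots,\gamma_n)$ in $\Gamma$ with $\gamma_{i-1}^{-1}\gamma_i \in S$. Let $\Cov_R(\gamma)$ be the least number of consecutive intervals, sharing their endpoints, into which $[0,n]$ can be cut so that $\pi \circ \gamma$ has diameter at most $R$ on each. If there is no such partition, set $\Cov_R(\gamma)=\infty$.

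\begin{prop} \label{prop:distance}
There is a constant $C$ such that for every path $\gamma$ and every integer $h \geq 1$,
$$ |\gamma_0^{-1} \gamma_n| \leq C \sum_{m=1}^{\nu} h^{2m-1} \, \Cov_{h^m}(\gamma) . $$
\end{prop}

The proof needs three lemmas. Let $\Lambda_j = \F[A \times \cdots \times A]$, with $j$ factors. We regard $\Lambda_j$ as a subring of $\Lambda_{j+1}$ by appending the identity. A chain $y$ of length $j$ defines a ring homomorphism
$$ y : \Lambda_j \to K, \qquad (a_1,\ldots,a_j) \mapsto y_1(a_1) \cdots y_j(a_j) . $$
For $1 \leq h_1 \leq \cdots \leq h_j$, let $\Lambda_j(h_1,\ldots,h_j)$ be the span of the elements $(a_1,\ldots,a_j)$ with $|a_l|_1 \leq h_l$. An \emph{$(I,C)$-brick} is a set of the form
$$ \big\{ (b_1 e_1^{u_1},\ldots,b_j e_j^{u_j}) \ : \ 0 \leq u_l \leq C h_l \text{ for } l \in I , \ u_l = 0 \text{ for } l \notin I \big\} , $$
where $b_l,e_l \in A$ satisfy $|b_l|_1 \leq C$ and $|e_l|_1 \leq 1$.

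\begin{lem} \label{lem:division}
Let $Y$ be a set of chains of length $j$. There are a constant $C$ and a finite set $F \subset \Lambda_j$, killed by every $y \in Y$, with the following property. For any $1 \leq h_1 \leq \cdots \leq h_j$ there is a union $\Sigma$ of at most $C$ sets, each an $(I,C)$-brick with $I$ independent for some $y \in Y$, such that every $\phi \in \Lambda_j(h_1,\ldots,h_j)$ can be written as
$$ \phi = \phi_0 + \sum_{f \in F} \phi_f f , \qquad \phi_0,\phi_f \in \Lambda_j(Ch_1,\ldots,Ch_j) , $$
with $\phi_0$ supported on $\Sigma$.
\end{lem}

\begin{proof}
If $Y$ is empty, take $F = \{1\}$ and $\phi_0=0$. Otherwise write $\Lambda_j$ as a quotient of a polynomial ring with $j$ blocks of variables. The $l$-th block stands for the basis of the $l$-th copy of $A$ and its inverses. Let $\mathfrak a$ be the ideal of polynomials killed by all $y \in Y$.

A monomial has a vector $(d_1,\ldots,d_j)$ of degrees in the blocks. Order monomials by comparing these vectors lexicographically, breaking ties by any monomial order. Take a Gr\"obner basis of $\mathfrak a$ for this order \cite[Chapter 2]{CLO}, and let $F$ be its image in $\Lambda_j$.

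Lift $\phi$ to a polynomial whose monomials have $d_l \leq h_l$, and divide it by the Gr\"obner basis. Each step replaces a monomial by smaller ones. The change in the degree vector is zero or has a negative first non-zero entry, and its entries are bounded in absolute value by a constant $B$. So none of the quantities
$$ \sum_{i \leq l} (B+1)^{l-i} d_i , \qquad 1 \leq l \leq j , $$
ever increases. Since $h_i \leq h_l$ for $i \leq l$, all monomials of the quotients and of the remainder have $d_l \leq Ch_l$.

The monomials of the remainder are \emph{standard}: they are not divisible by any leading monomial of the basis. Let $D \geq 1$ bound all exponents in these leading monomials. Given a standard monomial, let $Z$ be the set of variables whose exponent in it is at least $D$. The monomial is the product of a monomial of bounded degree and a monomial in $Z$. Moreover, every monomial in $Z$ is standard, so $\mathfrak a \cap \F[Z] = 0$.

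It follows that some $y \in Y$ is injective on $\F[Z]$. Otherwise we could multiply non-zero elements of the kernels, and get a non-zero element of $\mathfrak a \cap \F[Z]$. As $\dim y_l \leq 1$, the set $Z$ has at most one variable in each block, and the set $I$ of blocks that it meets is independent for $y$. There are boundedly many choices for $Z$ and for the bounded factor, and each gives a brick.
\end{proof}

For $\bx = (\xi_1,\ldots,\xi_j) \in \Xi^j$, define a linear map $\Phi_{\bx} : \Lambda_j \to \fn$ recursively by
$$ \Phi_{\xi_1}(a_1) = a_1.\xi_1 , \qquad
\Phi_{\xi_1,\ldots,\xi_j}(a_1,\ldots,a_j) = a_j . \big[ \xi_j , \Phi_{\xi_1,\ldots,\xi_{j-1}}(a_1,\ldots,a_{j-1}) \big] . $$
Splitting each $\xi_l$ into weight vectors shows that
\begin{equation} \label{eqn:Phi}
\Phi_{\bx}(\phi) = \sum_y y(\phi) \, v_{\bx,y} ,
\end{equation}
where the sum is over the chains of length $j$, and $v_{\bx,y} \in \fu$ does not depend on $\phi$. For $\xi \in \fn$ write $\|\xi\| = |\exp \xi|$.

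\begin{lem} \label{lem:brick}
For every $C$ there is $C'$ such that, if $\phi$ is supported on an $(I,C)$-brick, then
$\|\Phi_{\bx}(\phi)\| \leq C' \prod_{l \in I} h_l$.
\end{lem}

\begin{proof}
By the Lazard correspondence,
\begin{equation} \label{eqn:norm}
\|\xi+\eta\| \leq C_1 (\|\xi\| + \|\eta\|) , \qquad \|[\xi,\eta]\| \leq C_1 (\|\xi\| + \|\eta\|) .
\end{equation}
Let $e \in A$ with $|e|_1 \leq 1$, and let $\zeta_0,\ldots,\zeta_n \in \fn$. For $1 \leq z < p$,
$$ \prod_{u=0}^n \exp(z \, e^u.\zeta_u) = \exp(\zeta_0)^z \, e \, \exp(\zeta_1)^z \, e \cdots e \, \exp(\zeta_n)^z \, e^{-n} . $$
So \eqref{eqn:sum} and a bounded number of applications of \eqref{eqn:norm} give
\begin{equation} \label{eqn:sweep}
\Big\| \sum_{u=0}^n e^u.\zeta_u \Big\| \leq C_2 \sum_{u=0}^n (1 + \|\zeta_u\|) .
\end{equation}
Now $\Phi_{\bx}(\phi) = b_j . \sum_u e_j^u . \zeta_u$. The sum has at most $Ch_j+1$ terms if $j \in I$, and one term otherwise. For $j=1$ each $\zeta_u$ lies in $\F \xi_1$. For $j>1$ we have $\zeta_u = [\xi_j, \Phi_{\xi_1,\ldots,\xi_{j-1}}(\phi_u)]$, with $\phi_u$ supported on an $(I \setminus \{j\},C)$-brick. The lemma follows from \eqref{eqn:norm} and \eqref{eqn:sweep} by induction on $j$.
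\end{proof}

Next we describe the errors that remain after a path has been shortened on the scales below $h^m$. A \emph{pattern} consists of a length $j<d$, a sequence $\bx \in \Xi^j$, an element $f \in \Lambda_j$, and integers $1 \leq m_1 \leq \cdots \leq m_j$, such that every chain $y$ of length $j$ satisfies
\begin{equation} \label{eqn:pattern}
y(f) \neq 0 \quad \Longrightarrow \quad \nu_l(y) \geq m_l \text{ for all } l .
\end{equation}
The \emph{level} of the pattern is $m_j$. Given $h$, let $\Ee_m(C)$ be the sum of the spaces
$$ \Phi_{\bx} \big( f \cdot \Lambda_j(Ch^{m_1},\ldots,Ch^{m_j}) \big) $$
over all patterns of level $m$ with $f \in \Lambda_j(C,\ldots,C)$. These patterns form a finite set that does not depend on $h$. Let $\fn(R)$ be the Lie algebra over $\F$ generated by $\{ a.\xi : |a|_1 \leq R, \ \xi \in \Xi \}$.

\begin{lem} \label{lem:errors}
For every $C \geq 1$ there is $C'$ such that the following hold for all $h \geq 1$ and $1 \leq m \leq \nu+1$.
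\begin{enumerate}
\item[(a)] $a.\Ee_m(C) \subset \Ee_m(C')$ if $|a|_1 \leq Ch^m$, and $[\fn(Ch^m),\Ee_m(C)] \subset \Ee_m(C')$.
\item[(b)] $\fn(Ch) \subset \Ee_1(C')$, \ $\Ee_m(C) \subset \fn(C'h^m)$, \ and $\Ee_{\nu+1}(C) = 0$.
\item[(c)] If $m \leq \nu$, every $\zeta \in \Ee_m(C)$ is a sum $\zeta' + \zeta''$, where $\zeta' \in \Ee_m(C')$, $\|\zeta'\| \leq C' h^{2m-1}$ and $\zeta'' \in \Ee_{m+1}(C')$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Acting by $a$ multiplies the argument of $\Phi_{\bx}$ by $(1,\ldots,1,a)$. This gives the first inclusion. For $\xi \in \Xi$,
$$ [a.\xi , \Phi_{\bx}(f\phi)] = \Phi_{\bx,\xi} \big( f \phi \cdot (1,\ldots,1,a^{-1},a) \big) . $$
This vanishes if $j+1=d$. Otherwise $(\bx,\xi)$, $f$ and $(m_1,\ldots,m_j,m_j)$ form a pattern, because $\nu_{j+1} \geq \nu_j$ along every chain. By the Jacobi identity, bracketing with an element of $\fn(Ch^m)$ is a linear combination of compositions of fewer than $d$ such operations.

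(b) The generators of $\fn(Ch)$ lie in $\Ee_1(C)$, by taking $j=1$ and $f=1$. So the first inclusion follows from (a). The second is immediate from the definition of $\Phi_{\bx}$. In a pattern of level $\nu+1$ every chain kills $f$, so $\Ee_{\nu+1}(C)=0$ by \eqref{eqn:Phi}.

(c) The number of patterns is bounded, so by \eqref{eqn:norm} it is enough to treat $\zeta = \Phi_{\bx}(f\phi)$ for one pattern. Apply Lemma \ref{lem:division} to $\phi$, with $h_l = Ch^{m_l}$ and
$$ Y = \{ y \ : \ y(f) \neq 0 , \ \nu_j(y) = m \} . $$
Put $\zeta' = \Phi_{\bx}(f\phi_0)$ and $\zeta'' = \sum_{f' \in F} \Phi_{\bx}(ff'\phi_{f'})$. Clearly $\zeta' \in \Ee_m(C')$.

If $y(ff') \neq 0$, then $y(f) \neq 0$ and $y \notin Y$, so $\nu_j(y) \geq m+1$. Thus $\bx$, $ff'$ and $(m_1,\ldots,m_{j-1},m+1)$ form a pattern, and $\zeta'' \in \Ee_{m+1}(C')$.

The element $f \phi_0$ is a sum of boundedly many elements supported on bricks. For each of these bricks, $I$ is independent for some $y \in Y$. By \eqref{eqn:pattern} and Lemma \ref{lem:nu},
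$$ \sum_{l \in I} m_l \leq \sum_{l \in I} \nu_l(y) \leq 2\nu_j(y)-1 = 2m-1 . $$
Lemma \ref{lem:brick} and \eqref{eqn:norm} now give $\|\zeta'\| \leq C'h^{2m-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:distance}]
We may assume that $\Cov_h(\gamma)$ is finite. For $1 \leq m \leq \nu$, let $\Pp_m$ be the common refinement of optimal partitions for $R = h^m,\ldots,h^\nu$. Then $\Pp_{m-1}$ refines $\Pp_m$, and $|\Pp_m| \leq \sum_{k=m}^\nu \Cov_{h^k}(\gamma)$. So it suffices to prove the bound $C \sum_m h^{2m-1} |\Pp_m|$.

For an interval $J = [u,v]$ put $g_J = \gamma_u^{-1}\gamma_v$. If $J \in \Pp_m$ and $i \in J$, then moving all factors from $A$ to the right shows that
\begin{equation} \label{eqn:local}
\gamma_u^{-1} \gamma_i \in \exp(\fn(h^m)) \, a \qquad \text{for some $a \in A$ with } |a|_1 \leq h^m .
\end{equation}
We prove by induction on $m$ that for each $J \in \Pp_m$ we can write $g_J = \exp(\zeta_J) w_J$, where
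\begin{equation} \label{eqn:induction}
\zeta_J \in \Ee_{m+1}(C) , \qquad
|w_J| \leq C \sum_{k=1}^m h^{2k-1} \, \# \{ J' \in \Pp_k : J' \subset J \} .
\end{equation}
The constant $C$ will be increased only a bounded number of times.

We first write $g_J = \exp(\zeta) w$ with $\zeta \in \Ee_m(C)$. For $m=1$ take $w = \pi(g_J)$, and use \eqref{eqn:local} and Lemma \ref{lem:errors}(b). Here $|w| \leq Ch$. For $m>1$, let $J_1,\ldots,J_q$ be the intervals of $\Pp_{m-1}$ inside $J$, in order, and take
$$ w = w_{J_1} \cdots w_{J_q} = \Big( \prod_{i=1}^q \exp \big( - (g_{J_1} \cdots g_{J_{i-1}}) . \zeta_{J_i} \big) \Big) g_J . $$
Recall that brackets of length $d$ vanish. So \eqref{eqn:local} and Lemma \ref{lem:errors}(a),(b) show that the Lie algebra generated by the arguments of these exponentials lies in $\Ee_m(C)$, with $C$ independent of $q$. By the Baker--Campbell--Hausdorff formula, the product in parentheses is $\exp(-\zeta)$ with $\zeta \in \Ee_m(C)$.

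Now split $\zeta = \zeta'+\zeta''$ by Lemma \ref{lem:errors}(c), and set
$$ w_J = \exp(\zeta') w , \qquad \exp(\zeta_J) = \exp(\zeta'+\zeta'') \exp(-\zeta') . $$
Then $|w_J| \leq |w| + Ch^{2m-1}$. Also, $\zeta_J$ is a linear combination of iterated brackets in $\zeta'$ and $\zeta''$, each of which involves $\zeta''$. So $\zeta_J \in \Ee_{m+1}(C)$ by Lemma \ref{lem:errors}(a),(b). This proves \eqref{eqn:induction}.

For $m = \nu$ we have $\zeta_J=0$. Hence $\gamma_0^{-1}\gamma_n$ is the product of the $w_J$ over $J \in \Pp_\nu$, and the bound follows.
\end{proof}

\section{The Random Walk on $G$} \label{sec:walk}

We can now state the main result.

\begin{thm} \label{thm:main}
Let $K$ be a field of characteristic $p \geq d$, and let $G \leq \GL_d(K)$ be infinite and finitely generated. Let $X_t$ be a symmetric random walk whose step distribution has finite support generating $G$. Put $\nu = \nu(G)$. There are constants $c,C>0$ such that the following hold for all $t \geq 2$.
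\begin{enumerate}
\item[(i)] If $\nu < \infty$, then
$$ c \, t^{1-1/(2\nu)} \leq \E|X_t| \leq C \, t^{1-1/(2\nu)} . $$
Unless $G$ is virtually abelian, the same bounds hold for the entropy $H(X_t)$.
\item[(ii)] If $\nu = \infty$, then $\E|X_t| \geq c \, t/\log t$.
\end{enumerate}
Every positive integer $\nu$ is the index of a subgroup of $\GL_{\nu+1}(\F(\alpha,\beta))$, for every prime $p>\nu$.
\end{thm}

This section proves the entropy lower bounds, and the proof of the theorem is completed in Section \ref{sec:proof}. For the rest of this section $G$ is virtually solvable. We write
$$ \delta = \delta(t) = \frac{H(X_t) + \log(t+1)}{t} . $$

For subspaces $V,V'$ of a vector space, put $[V:V'] = \dim \big( (V+V')/V' \big)$. This quantity is monotone in $V$. It does not increase if we intersect both spaces with a third one, or apply a linear map to both.

\subsection{Almost Invariant Subspaces}

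The next proposition turns small entropy into a statement of linear algebra. Bounding entropy from below by re-sampling steps inside an abelian subgroup is a known method; see \cite{EF}. So is the use of a single increment of the entropy \cite{KV,BDKY}. The subspaces come from the construction of Harder and Narasimhan \cite{HN}, applied to a supermodular function defined by the walk.

\begin{prop} \label{prop:subspaces}
Let $0 \neq \xi \in \fn$ and let $T \subset G$ be finite. There is a constant $C$ such that, whenever $\delta \leq 1/C$, there is an increasing family $V(s)$, $0 \leq s \leq 1$, of $\F$-subspaces of $\fn$ with $\xi \in V(0)$, $\dim V(1) \leq C \delta t$, and
\begin{equation} \label{eqn:almost}
[ \, g.V(s) : V(s') \, ] \leq \frac{C\delta}{s'-s} \qquad \text{for all } g \in T \text{ and } s < s' .
\end{equation}
\end{prop}

\begin{proof}
Let $\tilde\mu$ be a fixed convolution power of the lazy version of $\mu$, whose support contains $T$ and $\exp(\F \xi)$. For some $\theta > 0$ we can sample from $\tilde\mu$ as follows. With probability $\theta$ the step is \emph{marked}, and is uniform in $\exp(\F\xi)$. Otherwise it is drawn from some other distribution. Let $g_1,g_2,\ldots$ be independent steps of this kind, and let $Z_n = g_1 \cdots g_n$. Entropy is subadditive and non-decreasing in time. Conditioning on the number of lazy steps therefore gives $H(Z_t) \leq C \delta t$.

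Let $W_n$ be the $\F$-span of the vectors $Z_{i-1}.\xi$ over the marked times $i \leq n$. We claim that
\begin{equation} \label{eqn:rank}
\E \dim W_t \leq C \delta t .
\end{equation}
Let $\eps_i$ be independent uniform elements of $\F$. For $z \in \F$, replace each marked step $g_i$ by $\exp(z\eps_i\xi) g_i$. The new product is
$$ Z(z) = \Big( \prod_{i \leq t \text{ marked}} \exp \big( z \eps_i \, Z_{i-1}.\xi \big) \Big) Z_t , $$
and it has the same law as $Z_t = Z(0)$. By \eqref{eqn:sum}, the sum of $\eps_i \, Z_{i-1}.\xi$ over the marked times $i \leq t$ is a function of the $p$ variables $Z(z)$. So its entropy is at most $pH(Z_t)$. Given the original steps and marks, this sum is uniform on $W_t$. So its entropy is at least $\log p \cdot \E \dim W_t$. This proves \eqref{eqn:rank}.

By \eqref{eqn:rank} there is $n<t$ for which
$$ \Delta = \E \dim W_{n+1} - \E \dim W_n \leq C\delta . $$
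The marked times $2,\ldots,n+1$ contribute to $W_{n+1}$ a subspace $g_1.W'$, where $W'$ is a copy of $W_n$ independent of the first step and its mark. So $\Delta = \E[W_{n+1} : g_1.W']$. A marked step fixes $\xi$, and hence $\Delta = \theta \, \Pr[\xi \notin W_n]$.

For a finite dimensional subspace $U \subset \fn$, define
$$ \psi(U) = \E \dim (U \cap W_n) . $$
This function is supermodular:
\begin{equation} \label{eqn:super}
\psi(U+U') - \psi(U') \geq \psi(U) - \psi(U \cap U') .
\end{equation}
Since $W_n \subset W_{n+1}$, it also satisfies
\begin{equation} \label{eqn:harmonic}
\sum_g \tilde\mu(g) \, \psi(g^{-1}.U) = \E \dim (U \cap g_1.W') \geq \E \dim (U \cap W_{n+1}) - \Delta \geq \psi(U) - \Delta .
\end{equation}

For $\lambda > 0$ let $U_\lambda$ be a subspace maximizing $\psi_\lambda(U) = \psi(U) - \lambda \dim U$. A maximizer exists, because all values of $W_n$ lie in one finite subspace, and intersecting $U$ with that subspace does not decrease $\psi_\lambda$. Comparing with $U=0$ gives $\dim U_\lambda \leq C\delta t/\lambda$. If $\delta$ is small, then $\Pr[\xi \in W_n] > 1/2$. In that case $\xi \in U_{1/2}$, since otherwise adding $\xi$ would increase $\psi_{1/2}$.

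Every translate of $U_\lambda$ has $\psi_\lambda$ at most the maximum. By \eqref{eqn:harmonic}, the $\tilde\mu$-average of the deficits is at most $\Delta$. As $\tilde\mu$ is symmetric, for each $g \in T$ the space $U = g.U_\lambda$ has $\psi_\lambda(U) \geq \max \psi_\lambda - C\delta$. Let $\lambda' < \lambda$, $U' = U_{\lambda'}$ and $q = [U:U']$. Comparing $U$ with $U \cap U'$, and $U'$ with $U+U'$, we get from \eqref{eqn:super} that
$$ \lambda q - C\delta \leq \psi(U) - \psi(U \cap U') \leq \psi(U+U') - \psi(U') \leq \lambda' q . $$
Thus $q \leq C\delta/(\lambda-\lambda')$. For $U = U_\lambda$ the same argument has no error term, and gives $U_\lambda \subset U_{\lambda'}$. We may therefore take $V(s) = U_{1/2-s/4}$.
\end{proof}

\subsection{The Entropy of $X_t$}

We show that a family as in Proposition \ref{prop:subspaces} must be large. To compare dimensions over different fields we need the following lemma. Its proof is the dimension count familiar from Hopf's lemma on bilinear maps. For $\Fb$-subspaces $B,Q \subset K$, let $BQ$ be the span of the products of their elements.

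\begin{lem} \label{lem:hopf}
Let $k$ be an algebraically closed subfield of $K$, and let $B,Q \subset K$ be non-zero finite dimensional $\Fb$-subspaces. Then
$$ \dim_{\Fb} BQ \geq \Big\lfloor \frac{\dim_k kB}{\dim_k kQ} \Big\rfloor \dim_{\Fb} Q . $$
\end{lem}

\begin{proof}
Let $n$ be the integer part in the statement. It suffices to find non-zero $b_1,\ldots,b_n \in B$ for which the sum of the spaces $b_i kQ$ is direct. Choose $b_1$ arbitrarily. Suppose that $b_1,\ldots,b_i$ have been chosen, with $i<n$, and let $M$ be the sum so far. Consider the projective variety over $k$
$$ \big\{ ([b],[q],[m]) \in \mathbf P(kB) \times \mathbf P(kQ) \times \mathbf P(M) \ : \ bq \in km \big\} . $$
Its projection to the last two factors is injective. So its dimension is at most $(i+1)\dim_k kQ - 2$, which is less than that of $\mathbf P(kB)$. Its image in $\mathbf P(kB)$ is therefore a proper closed subset. Since $\Fb$ is infinite, $B$ is Zariski dense in $kB$, and we can choose $b_{i+1} \in B$ outside this image. Then $b_{i+1} kQ \cap M = 0$.
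\end{proof}

\begin{lem} \label{lem:tame}
If $G$ is tame and not virtually abelian, then $H(X_t) \geq c \, t^{1-1/(2\nu)}$ for all $t \geq 1$.
\end{lem}

\begin{proof}
Some weight of $\fu$ has dimension $1$. Otherwise a finite index subgroup of $A$ would centralize $N$. Since $\Gamma$ is finitely generated, $N$ would then be finitely generated, hence finite, and $G$ would be virtually abelian. So, by Lemma \ref{lem:nu}, we can fix a chain $y$ of some length $j$ with $\nu_j = \nu$ and $\omega_j = 2\nu-1$.

Let $\eta_l,v_l,a_l,x_l$ be as in Definition \ref{dfn:index}. The vector $v_j$ depends linearly on $\eta_1$, and $P_{y_1}\fn$ spans $\fu_{y_1}$. So we may assume that $\eta_1 = P_{y_1}\xi$ with $\xi \in \fn$. Choose a basis $(\zeta_i)$ of $\fu$ inside $\fn$. Let $\mathcal K \subset K$ be the $\Fb$-span of $1$ and of the coordinates of all the $\eta_l$ in this basis.

Assume for now that $\delta$ is smaller than a suitable constant. Apply Proposition \ref{prop:subspaces} to $\xi$, with $T$ consisting of the $a_l$ and of the elements $\exp(z\zeta_i)$, $z \in \F$. Let $V_l(s)$ be the $\Fb$-span of $\mathcal K^l P_{y_l} V(s)$, and let
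$$ L_l(s) = \{ x \in K \ : \ x v_l \in V_l(s) \} . $$
From here on dimensions are over $\Fb$ unless indicated. The spaces $L_l(s)$ increase with $s$, have dimension at most $C\delta t$, and $1 \in L_1(0)$. Since $a_l$ acts on $\fu_{y_l}$ as $x_l$, \eqref{eqn:almost} gives
\begin{equation} \label{eqn:L almost}
[ \, x_l L_l(s) : L_l(s') \, ] \leq \frac{C_1\delta}{s'-s} \qquad \text{for } s<s' .
\end{equation}
We also have
\begin{equation} \label{eqn:transfer}
L_{l-1}(s) \subset L_l(s') \qquad \text{for } s' \geq s + \tfrac{1}{2j} .
\end{equation}
Indeed, for such $s,s'$ and small $\delta$ the right side of \eqref{eqn:almost} is less than $1$, so $\exp(z\zeta_i).V(s) \subset V(s')$. For $v \in V(s)$, the vector $\exp(z\zeta_i).v$ is a polynomial in $z$ of degree less than $p$, with linear coefficient $[\zeta_i,v]$. Hence $[\zeta_i,v] \in V(s')$. As $[\eta_l,P_{y_{l-1}}v] = P_{y_l}[\eta_l,v]$, we get $[\eta_l,V_{l-1}(s)] \subset V_l(s')$. This implies \eqref{eqn:transfer}.

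Put $h = \lfloor 1/\delta \rfloor$. Let $B_l$ be the span of the monomials $x_1^{u_1} \cdots x_l^{u_l}$ with $0 \leq u_i \leq h^{\nu_i}$, and let $B_0 = \Fb$. Lemma \ref{lem:division}, applied to the single chain $(y_1,\ldots,y_l)$, shows that
\begin{equation} \label{eqn:doubling}
\dim B_l B_l \leq C h^{\omega_l} .
\end{equation}
We prove by induction on $l$ that
\begin{equation} \label{eqn:fill}
\dim \big( L_l(l/j) \cap B_l \big) \geq c \, h^{\omega_l} .
\end{equation}
Let $Q = L_{l-1}((l-1)/j) \cap B_{l-1}$, or $Q = \Fb$ if $l=1$. Then $\dim Q \geq c h^{\omega_{l-1}}$, where $\omega_0=0$. Also $Q \subset L_l(s_0)$ for $s_0 = (l-\frac12)/j$, by \eqref{eqn:transfer}. If $x_l=1$, then $\omega_l = \omega_{l-1}$ and \eqref{eqn:fill} follows.

Suppose that $x_l$ is transcendental. Let $k$ be the algebraic closure of $\Fb(x_l)$ in $K$, and let $b = \dim_k kQ$. By \eqref{eqn:nu}, $B_{l-1}$ contains $h^{\nu_l-1}$ monomials that are linearly independent over $k$. By \eqref{eqn:doubling}, $\dim B_{l-1}Q \leq C \dim Q$. So Lemma \ref{lem:hopf} gives
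\begin{equation} \label{eqn:b}
b \geq c \, h^{\nu_l-1} .
\end{equation}

Every finite dimensional $\Fb$-subspace $Q' \subset K$ containing $Q$ satisfies
\begin{equation} \label{eqn:boundary}
\dim (Q' + x_l Q') \geq \dim Q' + b .
\end{equation}
To see this, let $M$ be a complement of $Q'$ in $Q'+x_lQ'$. The image of $Q'$ in the $k$-vector space $K/kM$ is finite dimensional over $\Fb$ and invariant under $x_l$. Since $x_l$ is transcendental, this image is zero. So $Q \subset kM$ and $\dim M \geq b$.

Let $\eps = 2C_1\delta/b$, and for integers $0 \leq u \leq 1/(2j\eps)$ put
$$ Q_u = L_l(s_0+u\eps) \cap (Q + x_l Q + \cdots + x_l^u Q) . $$
By \eqref{eqn:L almost}, $Q_{u+1}$ contains a subspace of $Q_u + x_lQ_u$ of codimension at most $b/2$. Together with \eqref{eqn:boundary}, this gives $\dim Q_{u+1} \geq \dim Q_u + b/2$. Take
$$ u = \min \big\{ h^{\nu_l} , \lfloor 1/(2j\eps) \rfloor \big\} . $$
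By \eqref{eqn:b}, $u \geq c h^{\nu_l}$ when $\delta$ is small. Then $Q_u \subset L_l(l/j) \cap B_l$, and
$$ \dim Q_u \geq ub/2 \geq c \, h^{2\nu_l-1} = c \, h^{\omega_l} . $$
This proves \eqref{eqn:fill}.

Taking $l=j$ we get $C \delta t \geq c \, \delta^{-(2\nu-1)}$, that is, $\delta \geq c \, t^{-1/(2\nu)}$. The last inequality is trivially true when $\delta$ is not small. So $H(X_t) + \log(t+1) \geq c \, t^{1-1/(2\nu)}$ for all $t \geq 1$. Since $H(X_t) \geq H(X_1) > 0$, the logarithm can be absorbed into the constant.
\end{proof}

\begin{lem} \label{lem:wild}
If $G$ is virtually solvable and not tame, then $H(X_t) \geq c \, t/\log t$ for all $t \geq 2$.
\end{lem}

\begin{proof}
Choose $i$ with $M_i \neq 0$ and $\dim \chi_i \geq 2$. Take $\xi \in \fn_{i-1} \setminus \fn_i$, and take $g,g' \in G_0$ such that $x = \chi_i(g)$ and $x' = \chi_i(g')$ are algebraically independent. Let $\ell : \fn_{i-1} \to K$ be the $i$-th entry, scaled so that $\ell(\xi)=1$. As before, we may assume that $\delta$ is small. Apply Proposition \ref{prop:subspaces} with $T = \{g,g'\}$, and put
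$$ L(s) = \ell \big( V(s) \cap \fn_{i-1} \big) \cap \F[x,x'] , \qquad D(s) = \dim_{\F} L(s) . $$
Then $1 \leq D(s) \leq Ct$. Both $[xL(s):L(s')]$ and $[x'L(s):L(s')]$ are at most $C_1\delta/(s'-s)$.

Fix a monomial order. The leading monomials of $L(s)$ form a set of $D(s)$ points in $\Z^2$, and this set meets at least $\sqrt{D(s)}$ rows or at least $\sqrt{D(s)}$ columns. So one of $L(s)+xL(s)$ and $L(s)+x'L(s)$ has dimension at least $D(s)+\sqrt{D(s)}$. For $s' = s + 2C_1\delta/\sqrt{D(s)} \leq 1$ we get $D(s') \geq D(s) + \frac12\sqrt{D(s)}$, and hence
$$ \log D(s') - \log D(s) \geq \frac{1}{4\sqrt{D(s)}} = \frac{s'-s}{8C_1\delta} . $$
Iterating from $s=0$ until $s \geq 1/2$ gives $\log (Ct) \geq c/\delta$. So $\delta \geq c/\log t$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{sec:proof}

\begin{proof}
We begin with the lower bounds. By Lee and Peres \cite{LP}, $\E|X_t| \geq c\sqrt t$ on every infinite finitely generated group. This is the lower bound on the distance when $\nu = 1$. Since balls grow at most exponentially, $H(X_t) \leq C(1+\E|X_t|)$, and therefore
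\begin{equation} \label{eqn:entropy}
H(X_t) \leq C \, \E|X_t| .
\end{equation}
If $G$ is virtually abelian then $N$ is finite, so all weights have dimension $0$ and $\nu=1$. Hence Lemmas \ref{lem:tame} and \ref{lem:wild}, together with \eqref{eqn:entropy}, give all the remaining lower bounds for virtually solvable $G$. If $G$ is not virtually solvable, it contains a non-abelian free group by the Tits alternative \cite{Tits}. Then $\max_g \Pr[X_t=g]$ decays exponentially by Kesten's theorem \cite{Kesten}. So $H(X_t) \geq ct$, and \eqref{eqn:entropy} completes the proof of (ii).

For the upper bound in (i), let $G$ be tame. Fix representatives for the right cosets of $\Gamma$, including the identity. Write $X_t = Y_t \tau_t$, where $Y_t \in \Gamma$ and $\tau_t$ is a representative. The increments of $Y_t$ lie in a finite set $S \subset \Gamma$, so $\gamma = (Y_0,\ldots,Y_t)$ is a path.

The process $\tau_t$ is a finite irreducible Markov chain with uniform stationary distribution. The increment of $\pi(Y_t) \in \Z^r$ is a function of $\tau_t$ and of the next step, and it changes sign when the step is reversed. As $\mu$ is symmetric, its stationary mean is zero. Solving the Poisson equation for $\tau_t$, we find a function $\varphi$ such that $\pi(Y_t) + \varphi(\tau_t)$ is a martingale with bounded increments.

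Let $R$ be large. Put $T_0=0$, and let $T_{i+1}$ be the first time after $T_i$ at which $\pi(Y)$ is at distance at least $R/4$ from $\pi(Y_{T_i})$. On $[T_i,T_{i+1}]$ the diameter of $\pi(Y)$ is at most $R$. By Doob's inequality, given the past up to $T_i$, we have $T_{i+1}-T_i \geq cR^2$ with probability at least $1/2$. On the other hand,
$$ \sum_{i \, : \, T_i < t} \min \{ T_{i+1}-T_i , \, cR^2 \} \leq t + cR^2 . $$
Taking expectations gives $\E \, \Cov_R(\gamma) \leq C(1+t/R^2)$.

Now apply Proposition \ref{prop:distance} with $h = \lceil t^{1/(2\nu)} \rceil$. For large $t$,
$$ \E|X_t| \leq C + C \sum_{m=1}^{\nu} h^{2m-1} \Big( 1 + \frac{t}{h^{2m}} \Big) \leq C \Big( h^{2\nu-1} + \frac{t}{h} \Big) \leq C \, t^{1-1/(2\nu)} . $$
Small $t$ are covered by enlarging $C$, and the upper bound on the entropy follows from \eqref{eqn:entropy}. The last assertion of the theorem is Example \ref{exa:all}.
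\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} G. Amir and B. Vir\'ag. Speed exponents of random walks on groups. \emph{Int. Math. Res. Not.} (2017). arXiv:1203.6226.

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.} 43 (2015).

\bibitem{BZ} J. Brieussel and T. Zheng. Speed of random walks, isoperimetry and compression of finitely generated groups. \emph{Ann. of Math.} 193 (2021).

\bibitem{BS} M. P. Brodmann and R. Y. Sharp. \emph{Local Cohomology}. Cambridge University Press, 1998.

\bibitem{CLO} D. Cox, J. Little and D. O'Shea. \emph{Ideals, Varieties, and Algorithms}. Springer, 1992.

\bibitem{Erschler} A. Erschler. On the asymptotics of drift. \emph{J. Math. Sci.} 121 (2004); and On drift and entropy growth for random walks on groups. \emph{Ann. Probab.} 31 (2003).

\bibitem{EF} A. Erschler and J. Frisch. Poisson boundary of group extensions. Preprint, 2022.

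\bibitem{EFR} A. Erschler, J. Frisch and M. Rychnovsky. Poisson boundary for upper-triangular groups. Preprint, 2023.

\bibitem{HN} G. Harder and M. S. Narasimhan. On the cohomology groups of moduli spaces of vector bundles on curves. \emph{Math. Ann.} 212 (1975).

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11 (1983).

\bibitem{Kesten} H. Kesten. Symmetric random walks on groups. \emph{Trans. Amer. Math. Soc.} 92 (1959).

\bibitem{Khukhro} E. I. Khukhro. \emph{$p$-Automorphisms of Finite $p$-Groups}. Cambridge University Press, 1998.

\bibitem{Lazard} M. Lazard. Sur les groupes nilpotents et les anneaux de Lie. \emph{Ann. Sci. \'Ecole Norm. Sup.} 71 (1954).

\bibitem{LP} J. R. Lee and Y. Peres. Harmonic maps on amenable groups and a diffusive lower bound for random walks. \emph{Ann. Probab.} 41 (2013).

\bibitem{Thompson} R. Thompson. The rate of escape of random walks on polycyclic and metabelian groups. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49 (2013). arXiv:1010.0983.

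\bibitem{Tits} J. Tits. Free subgroups in linear groups. \emph{J. Algebra} 20 (1972).

\bibitem{Yadin} A. Yadin. Rate of escape of the mixer chain. \emph{Electron. Commun. Probab.} 14 (2009).

\end{thebibliography}

\end{document}
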